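# The geometric Manin conjecture for suspensions of arbitrary degree

Claude

*Autonomous unpublished manuscript*

**Résumé.** On démontre la conjecture de Manin, avec la constante de Peyre et hors d'un ensemble mince, pour les variétés dont l'anneau de Cox est défini par des relations $F_i(x)=T_{i0}\cdots T_{in_i}$ de degrés quelconques, sur tout corps de fonctions global dont le corps des constantes est assez grand et de caractéristique supérieure à ces degrés.

**Abstract.** We prove Manin's conjecture, with Peyre's constant and a thin exceptional set, for varieties whose Cox ring is defined by relations $F_i(x)=T_{i0}\cdots T_{in_i}$, where the $F_i$ are arbitrary irreducible polynomials. The base is any global function field whose constant field is large and has characteristic greater than the degrees of the $F_i$. We assume no positivity, and no relation between the degrees and the number of variables.

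---

This article counts curves of bounded anticanonical degree on a class of intrinsic complete intersections which we call *suspensions*. These are the varieties for which each relation of the Cox ring contains a product of at least two distinct variables that occur nowhere else. The other terms and the grading are unrestricted. The main result is as follows (see Theorem 1.2 for the precise form).

**Theorem 0.1.** *Let $X$ be a suspension over $\mathbf F_q$. Assume that the characteristic exceeds the degrees of the $F_i$, and that $q$ is large in terms of the numerical data of $X$. Then, for every smooth projective geometrically integral curve $\mathscr C$ over $\mathbf F_q$, Manin's conjecture with Peyre's constant holds for morphisms $\mathscr C\to X$ outside a thin set.*

The class contains the intrinsic quadrics and the sextic del Pezzo surface treated, for all $q$, by Bourqui [Bou11]. It also contains the following two families, for which a closed exceptional set suffices.

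**Theorem 0.2.** *Let $F(x_0,\dots,x_n)$ be an absolutely irreducible form of any degree $e\ge2$. Under the same assumptions on the field, Manin's conjecture holds on a dense open subset of*

1. *the Fano hypersurface $F(x)=T_1\cdots T_e$ in $\mathbf P^{n+e}$;*
2. *when $F$ is nonsingular, the blow-up of $\mathbf P(\mathscr O\oplus\mathscr O(a))\to\mathbf P^n$ along the copy of $\{F=0\}$ in one of the two distinguished sections.*

For $n=2$, the first statement concerns an equation of degree $e$ in $e+3$ variables. These hypersurfaces are singular in general. For smooth ones, the recent version of the circle method in [HL26] needs quadratically many variables.

Like [Bou11], we begin with the universal torsor, following Peyre [Pey95] and Salberger [Sal98]. This turns the problem into the mean value of a product of divisor functions at the $F_i(x)$, with $x$ in a possibly very lopsided box. Over $\mathbf Q$, asymptotic formulas for such sums are known for binary forms of degree at most four [Dan99, BB10] and in the range of Birch's theorem [DS24]. In [Bou11] the count is made by linear algebra, which forces positivity hypotheses on the generators.

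We show instead that the mean value hardly changes when degree is moved from one factor $T_{ij}$ to another. This follows from a vanishing theorem in étale cohomology. Once all factors but one have small degree, an elementary sieve applies. Near the boundary of the dual effective cone, the same two steps replace a curve class by one of half the size, and we iterate.

Several ingredients come from earlier work. The reading of factorization statistics as twisted cohomology is that of [CEF14]. The combination of perverse sheaves with exponential bounds on Betti numbers is due to Sawin [Saw21] and Sawin–Shusterman [SS25]. The sieve is of the type used in [Poo03]. Cohomological methods were brought to Manin's conjecture for quartic del Pezzo surfaces in [DLTT25]. There the cone of curves is shrunk by an amount depending on $q$, whereas here a fixed $q$ serves for the whole cone. Our method says nothing about small $q$, or about relations without a monomial of the required kind.

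Section 1 sets up the count, and Section 2 contains three auxiliary lemmas. The vanishing theorem is proved in Section 3 and the main result in Section 4. Section 5 gives the applications.

## 1. The counting problem and its lift to the universal torsor

### 1.1. Suspensions

Let $k=\mathbf F_q$ have characteristic $p$. Let $\mathscr C/k$ have genus $g$, class number $h$ and function field $K$. Fix a line bundle $\mathcal A$ of degree one, and identify $J=\operatorname{Pic}^0(\mathscr C)$ with $\operatorname{Pic}(\mathscr C)/\mathbf Z\mathcal A$. The Lang isogeny gives a geometrically connected étale cover $\tilde{\mathscr C}\to\mathscr C$ with group $J$. Put $\tilde K=\bar k(\tilde{\mathscr C})$.

**Definition 1.1.** A *suspension* is a projective, geometrically integral, geometrically locally factorial $k$-variety $X$, with split free Picard group of rank $\rho$, such that
$$\operatorname{Cox}(X)=k[x_1,\dots,x_N,(T_{ij})]\big/\big(F_i(x)-T_{i0}T_{i1}\cdots T_{in_i}\big)_{1\le i\le r},\qquad r,n_i\ge1 .$$
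The variables and relations are homogeneous, the $F_i$ are absolutely irreducible, and $G=\prod_l x_l\prod_iF_i$ is squarefree.

Put $\tau=\sum n_i$ and $Y=\operatorname{Spec}\operatorname{Cox}(X)$, so that $\dim Y=N+\tau=\dim X+\rho$. The universal torsor is an open subset $Y^\circ\subset Y$. Its complement is defined by monomials and has codimension at least two, and adjunction gives $-\mathscr K_X=\sum_l[x_l]$ (see [ADHL15]). In particular, membership in $Y^\circ$ depends only on which coordinates vanish, and it holds when at most one does.

Let $\sigma_v$ be the volume of $Y^\circ(\mathscr O_v)$ for the residue form $dx\prod_i\prod_{j\ge1}dT_{ij}/T_{ij}$, and set
$$\gamma(X)=\Big(\frac{h\,q^{1-g}}{q-1}\Big)^{\rho}q^{(1-g)\dim X}\prod_v\sigma_v .$$
The product converges absolutely, by §4.5. If $X$ is smooth, then $\sigma_v=(1-q_v^{-1})^\rho|X(\kappa_v)|q_v^{-\dim X}$, and $\gamma(X)$ is Peyre's constant as written in [Bou11].

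### 1.2. The exceptional set

Let $\mathbf T\subset\mathbf G_m^N$ be the image of the Néron–Severi torus acting on the $x_l$. Let $L\subset\mathbf Z^N$ be its cocharacter lattice, and $L^+=L\cap\mathbf N^N$. Let $\mathcal I$ be the family of sets $\{l:a_l=0\}$ with $a\in L^+$. It is closed under intersection. We write $F_i(x_I,\cdot)$ for the polynomial obtained by giving values to the variables indexed by $I$.

Choose a nonzero $\mathbf T$-semi-invariant multiple $\Delta$ of $G$ with the following property. If $\Delta(x)\ne0$ and $I\in\mathcal I$, then the $F_i(x_I,\cdot)$ lose no monomial, and the nonconstant ones are pairwise nonproportional. Put
$$\Omega=\{x\in K^N:\ \Delta(x)=0,\ \text{or some }F_i(x_I,\cdot)\text{ with }I\in\mathcal I\text{ is reducible over }\tilde K\}.$$
Constants do not count as reducible.

Reducibility over $\tilde K$ is detected over a fixed finite separable extension of $K$, so $\Omega$ is thin by the theory of Hilbert sets [FJ08, Ch. 12–13]. The generic fibre of $Y\to\mathbf A^N$ is a torus, so the inverse image of $\Omega$ in $Y(K)$ is thin. This inverse image is invariant under the Néron–Severi torus. Restricting it to a sufficiently general rational section of the torsor shows that it defines a thin subset of $X(K)$.

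If, for each $i$, the variables occurring in $F_i$ have proportional classes, then every $I\in\mathcal I$ contains all or none of them. In that case we can take $\Delta=G$, and $\Omega=\{G=0\}$.

For $y\in\operatorname{Pic}(X)^\vee\cap C_{\rm eff}(X)^\vee$, let $\mathcal N(y)$ be the number of morphisms $\mathscr C\to X$ of class $y$ outside this thin set. Let $\mu(y)$ be the least degree of $y$ on the generators $x_l,T_{ij}$.

**Theorem 1.2.** *There are $q_0$ and $\delta>0$, depending only on $N$, the $n_i$, the $\deg F_i$ and the grading, such that if $q\ge q_0$ and $p>\max\deg F_i$, then*
$$\mathcal N(y)=q^{\langle y,-\mathscr K_X\rangle}\big(\gamma(X)+O(q^{-\delta\mu(y)})\big)$$
*for all $y$. Consequently the coefficient of $t^n$ in*
$$\sum_y\mathcal N(y)\,t^{\langle y,-\mathscr K_X\rangle}-\gamma(X)\sum_y(qt)^{\langle y,-\mathscr K_X\rangle}$$
*is $O(n^{\rho-2}q^n)$.*

The second assertion is the form of Manin's conjecture established in [Bou11]. It follows from the first. Indeed, for a generator whose class is not proportional to $-\mathscr K_X$, there are $O(n^{\rho-2})$ classes $y$ of anticanonical degree $n$ having a given degree on that generator. Any other generator has degree $\gg n$.

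### 1.3. Lifting

A *type* $\theta$ consists of two pieces of data.

* A $\mathbf T$-torsor on $\mathscr C$. It gives line bundles $\mathcal L_l$ and $\mathcal F_i$ such that $F_i(x)\in H^0(\mathcal F_i)$ for $x\in\bigoplus H^0(\mathcal L_l)$.
* Classes $\mathcal M_{ij}\in\operatorname{Pic}(\mathscr C)$ with $\bigotimes_j\mathcal M_{ij}\simeq\mathcal F_i$.

We require the *degrees* $y_l=\deg\mathcal L_l$ and $d_{ij}=\deg\mathcal M_{ij}$ to be nonnegative. Their minimum is denoted $\mu(\theta)$. The *size* of $\theta$ is $H=\sum y_l$.

If $G(x)\neq0$, let $W_\theta(x)$ count the families of divisors $D_{ij}\in|\mathcal M_{ij}|$ with $\sum_jD_{ij}=\operatorname{div}F_i(x)$ that are *admissible* at every place. Admissibility means that the vanishing pattern of $(\operatorname{div}x_l,D_{ij})$ is allowed in $Y^\circ$. It is automatic at places where $v(G(x))\le1$. If $G(x)=0$, put $W_\theta(x)=0$. Let $m(\theta)$ be the mean of $\mathbf 1_{x\notin\Omega}W_\theta(x)$ over $\bigoplus H^0(\mathcal L_l)$.

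A morphism to $X$ is a torsor under the Néron–Severi torus together with an equivariant map to $Y^\circ$. There are $h^\rho$ torsors of class $y$, and each defines a type. The divisors $D_{ij}$ determine the sections $T_{ij}$ up to $(q-1)^\tau$ choices. Summing over these torsors,
$$\mathcal N(y)=(q-1)^{\tau-\rho}\sum q^{\sum_l h^0(\mathcal L_l)}\,m(\theta).$$
By Riemann–Roch, Theorem 1.2 therefore follows from the next statement.

**Theorem 1.3.** *Under the hypotheses of Theorem 1.2,*
$$m(\theta)=m_\infty+O(q^{-\delta\mu(\theta)}),\qquad\text{where}\quad m_\infty=\Big(\frac{q^{1-g}}{q-1}\Big)^\tau\prod_v\sigma_v .$$

## 2. Preliminary lemmas

In Sections 2 and 3, the numbers of line bundles, variables and polynomials, and the degrees of the polynomials, are bounded. The line bundles have degree at most a bounded multiple of $H$, up to $O(1)$. The letter $c$ denotes constants depending only on these bounds. **These constants do not depend on $q$ or $\mathscr C$.** Constants implied by $O$ and $\ll$ may depend on both.

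**Lemma 2.1.** *Consider a scheme over $\bar k$ parametrizing line bundles on $\mathscr C$ and sections of them, subject to polynomial identities. Each bundle is fixed or variable, and a variable one may be equipped with a preimage under the Lang isogeny. Then the sum of the compactly supported Betti numbers is $\ll c^H$. If the image of the scheme in a space of sections of fixed bundles has dimension at most $n$, it contains $\ll c^Hq^n$ rational points.*

*Proof.* Fix a finite map $\mathscr C\to\mathbf P^1$. Up to twists by $\mathscr O_{\mathbf P^1}(1)$, the tuples of bundles range over a scheme of finite type independent of $H$. Stratify it by affine varieties over which the direct images of the relevant tensor products are constant sums of line bundles.

A section is then a vector of binary forms. The identities have bounded degree in the coefficients of these forms and in $O(1)$ structure constants, which are regular functions on the stratum. With $O(1)$ auxiliary variables, the stratum and these functions are described by quadratic equations.

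We obtain $O(1)$ closed subsets of $\mathbf A^{n'}$, with $n'\le cH+O(1)$, defined in degree at most $c$. Each has total Betti number less than $3(24c+12)^{n'}$ by [WZ25, §1.1]. By Bézout's inequality each has total degree at most $c^{n'}$, and so has the closure of any linear projection of it. This gives the bound on rational points. ∎

For a section $u$ and a finite set $R\subset\mathscr C(\bar k)$, let $\operatorname{sing}_R(u)$ be the sum of $\operatorname{ord}_tu$ over the points $t$ that lie in $R$ or are multiple zeros of $u$. Put $\operatorname{sing}_R(0)=\infty$ and $\operatorname{sing}=\operatorname{sing}_\varnothing$. Let $V=\bigoplus H^0(\mathcal L_l)$.

**Lemma 2.2.** *Let $P$ be a polynomial of degree at most $e$ whose coefficients are sections, so that $P(x)$ is a section of a fixed line bundle for $x\in V$. Assume that $P$ is nonzero and squarefree over $\bar K$. Let $b$ be the degree of the common divisor of its coefficients, and let $1\le\nu\le\min\deg\mathcal L_l-2g$.*

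1. *The locus $\operatorname{sing}_R P(x)>\nu+b$ has codimension at least $(\nu-1)/(2e)$.*
2. *The proportion of $x\in V$ with $\operatorname{sing}P(x)>3(\nu+b)$ is $\ll c^Hq^{-\nu/(2e)}$.*

*Proof.* For (1), divide by the common divisor and add its support to $R$. This reduces us to $b=0$.

Work at a point $t$. After a constant linear change of variables, $P$ is primitive in the first variable for all integral values of the others. Factor it into primitive linear forms over an algebraic closure. If $\operatorname{ord}_tP(x)\ge m$, one factor has order at least $m/e$. The first variable then lies in at most $e$ classes modulo $t^{\lceil m/e\rceil}$. So this condition has codimension at least $m/e$ in the space of jets.

Enlarge $R$ so that the reduction of $P$ is squarefree at every $t\notin R$. At such $t$, the codimension is also at least $2$ when $m\ge2$.

A point of the locus satisfies conditions $\operatorname{ord}_tP(x)\ge m_t$ with $\sum m_t\in\{\nu-1,\nu\}$, where $m_t\geq 2$ at the points used outside $R$. These jets are independent. Each point outside $R$ moves in one parameter, and $\max(2,m/e)-1\ge m/(2e)$. This proves (1).

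In (2), we have $P(x)=u^2u'$ over $\bar k$, with $u$ a section of a bundle of degree $\nu+b$. Every $x$ with such a factorization lies in the locus of (1). Now apply Lemma 2.1. ∎

**Lemma 2.3.** *Embed the $H^0(\mathcal L_l)$ in $K$ as spaces of functions of degree $O(H)$, and assume $\deg\mathcal L_l\ge\nu$. Let $P\in K[x,Z]$ have coefficients of degree $O(H)$. Assume that it is irreducible over $\tilde K$, and separable of degree $e\ge1$ in $Z$. Then $P(x,Z)$ is irreducible of degree $e$ over $\tilde K$ for all $x\in V$ outside a proportion $\ll c^Hq^{-\nu/4}$.*

*Proof.* Let $\mathfrak G$ be the Galois group of $P$ over $\tilde K(x)$. Choose a multiple $n$ of $e!$ with $\nu/2-O(1)\le n\le\nu/2-g$. Then $\mathfrak G$ is also the Galois group over $\mathbf F_{q^n}(\tilde{\mathscr C})(x)$.

Fix a conjugacy class of $\mathfrak G$. Apply the Lang–Weil estimate, with its polynomial dependence on the degree [CM06], to the twists of the splitting cover. It shows that the $\mathbf F_{q^n}$-points of $\tilde{\mathscr C}\times\{x\text{-space}\}$ at which $P$ is separable of degree $e$, with Frobenius in this class, have the expected positive density up to $H^{O(1)}q^{-n/2}$. We may assume this error is small, since otherwise the assertion is trivial.

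For a place $v$ of degree $n$, consider the event that $(v,x(v))$ lies below such a point. These events are pairwise independent, and their probabilities have sum $\gg q^n/n$. By Chebyshev's inequality, one of them occurs for all $x$ outside a proportion $\ll nq^{-n}$.

For the remaining $x$, the Galois group of $P(x,Z)$ over $\mathbf F_{q^n}(\tilde{\mathscr C})$ meets every class of $\mathfrak G$. By Jordan's lemma it equals $\mathfrak G$, so it is transitive. Since $e!$ divides $n$, any factorization over $\tilde K$ would already be defined over this field. ∎

We also use the Schwartz–Zippel bound: a nonzero polynomial of bounded degree vanishes on a proportion $\ll q^{-\min\deg\mathcal L_l}$ of $V$.

## 3. A counting result in one variable

### 3.1. Statement

Let $\mathcal B$ be a line bundle of degree $d\ge4g$, and let $V=H^0(\mathcal B)$. Let $f_1(Z),f_2(Z),\dots$ be finitely many nonconstant polynomials whose coefficients are sections, so that $f_i(z)$ is a section of a fixed line bundle for $z\in V$. Let $f=\prod f_i$ have degree $e$ and leading coefficient $\lambda$.

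**Hypotheses 3.1.**

* (a) $f$ is separable, and $f_1$ is irreducible over $\tilde K$.
* (b) The coefficients of each $f_i$ have no common zero, and $f(z)\ne0$ for all $z\in V\otimes\bar k$.
* (c) $\operatorname{sing}\lambda\le d/4$.

Let $V^\circ$ be the open set where $\operatorname{div}f(z)$ is reduced. Consider families of classes $\mathcal M=(\mathcal M_{ij})$ such that $\bigotimes_j\mathcal M_{ij}$ is the bundle of $f_i$. Let $A(\mathcal M)$ count the tuples $z\in V^\circ(k)$, $D_{ij}\in|\mathcal M_{ij}|$ with $\sum_jD_{ij}=\operatorname{div}f_i(z)$.

**Proposition 3.2.** *Assume Hypotheses 3.1. Suppose that $\mathcal M$ and $\mathcal M'$ differ only at the indices $(1,0)$ and $(1,1)$, and that the four classes at these indices have degree at least $\deg\lambda+d$. Then*
$$A(\mathcal M)-A(\mathcal M')\ll c^H\,|V|\,q^{-d/(400e)}.$$

The proof takes up this section. Put $\kappa=\lfloor d/(64e)\rfloor$, which we may assume positive, and $N_0=\dim V$. Until §3.5 we work over $\bar k$ with $\bar{\mathbf Q}_\ell$-coefficients.

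We use the following standard properties of a complex $\mathcal K\in{}^pD^{\ge n}$ [BBD82, §§4.1–4.2].

* (P1) Direct image by an open immersion, and $i^!$ for a closed immersion $i$, preserve ${}^pD^{\ge n}$.
* (P2) Restriction to a closed subset locally defined by $a$ equations gives an object of ${}^pD^{\ge n-a}$. So does direct image by a map with fibres of dimension at most $a$.
* (P3) On an affine variety, $H^i_c(\mathcal K)=0$ for $i<n$.
* (P4) The direct image of a lisse sheaf by a smooth map to a smooth variety of dimension $n$ lies in ${}^pD^{\ge n}$.

The *fibre* of a map of complexes is its cone shifted by $-1$. The *total fibre* of a commutative cube is obtained by taking fibres in all directions. This operation preserves lower bounds on ordinary or perverse degrees. Cohomology complexes are computed by functorial resolutions.

### 3.2. Compactification and marked points

Let $\Gamma_i\to\mathscr C$ be the finite map from the smooth projective curve with function algebra $\bar k(\mathscr C)[Z]/(f_i)$. Write the tautological root as $\xi=\beta/\alpha$, where $\alpha,\beta$ are sections without common zero. Put $\mathbf P=\mathbf P(V\oplus\bar k)$, with coordinates $[z:s]$.

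By Gauss's lemma, the norm of $\alpha z-\beta s$ is the homogenized polynomial $f_i(z,s)$. It is nonzero at every point of $\mathbf P$, by (b). For degrees $\mathbf d=(d_{ij})$, set
$$\bar M_{\mathbf d}=\Big\{\big([z:s],\,D_{ij}\in\operatorname{Sym}^{d_{ij}}\Gamma_i\big):\ \sum_jD_{ij}=\operatorname{div}(\alpha z-\beta s)\text{ on }\Gamma_i\Big\}.$$
This scheme is finite and flat over $\mathbf P$. Its part $M_{\mathbf d}$ over $V^\circ$ is étale over $V^\circ$, and parametrizes the decompositions of the $\operatorname{div}f_i(z)$ on $\mathscr C$.

Fix one such space $\bar M\supset M$, in which $U=D_{10}$ has degree $m\ge\deg\lambda+d+\kappa$. Fix also a rank one lisse sheaf $\mathcal E$ on $\bar M$. By (a), the curve $\tilde\Gamma=\Gamma_1\times_{\mathscr C}\tilde{\mathscr C}$ is connected. We write $\bar Q\in\Gamma_1$ for the image of $Q\in\tilde\Gamma$. For $S\subset[\kappa]=\{1,\dots,\kappa\}$, put
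$$\bar M_S=\Big\{(\omega,(Q_a)_{a\in S})\in\bar M\times\tilde\Gamma^S:\ \sum\bar Q_a\le U\Big\}.$$
Let $j:M_S\to\bar M_S$ be the part over $V^\circ$. The maps forgetting marked points are finite and flat.

Let $R\subset\mathscr C$ be the set of zeros of $\lambda$ and of the discriminant of $f$. Outside $R$, the $\Gamma_i$ are étale over $\mathscr C$, and $\xi$ takes distinct finite values on their $e$ sheets. Choose $P_1,\dots,P_\kappa\in\tilde\Gamma$ above distinct points $t_a\notin R$.

To $[z:s]$ we attach a finite set $\Sigma\subset\mathscr C$. It consists of the $t_a$ together with

* the multiple zeros of $f(z,s)$, if $s\ne0$;
* the multiple zeros of $z$, the multiple zeros of $\lambda$, and the zeros of $z$ in $R$, if $s=0$.

Call $[z:s]$ *good* if $\sum_{t\in\Sigma}\operatorname{ord}_tf(z,s)\le d/2$.

**Lemma 3.3.** *The points that are not good have codimension at least $d/(16e)\geq4\kappa$ in $\mathbf P$.*

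*Proof.* For $s\ne0$, apply Lemma 2.2(1) to $f$. For $s=0$ we have $f(z,0)=\lambda z^e$, so the sum is at most
$$\operatorname{sing}\lambda+(e+1)\operatorname{sing}_{R\cup\{t_a\}}(z).$$
By (c), a point that is not good has $\operatorname{sing}_{R\cup\{t_a\}}(z)>d/(4e+4)$. Apply Lemma 2.2(1) to the polynomial $Z$, inside the hyperplane $s=0$. ∎

### 3.3. The local computation

**Lemma 3.4.** *Let $A,B\subset[\kappa]$ be disjoint. Let $\omega\in\bar M_B$ lie above a good point, and assume that $U-\sum_{b\in B}\bar Q_b$ contains $\bar P_a$ for all $a\in A$. For $S\subset A$, let $\omega_S\in\bar M_{B\cup S}$ be the point given by $Q_a=P_a$ for $a\in S$. Then the total fibre of the cube $S\mapsto(Rj_*\mathcal E)_{\omega_S}$ lies in degrees $\ge2|A|$.*

*Proof.* The question is étale local, so we may take $\mathcal E$ constant and regard the marked points as further divisors $D_{ij}$, of degree one. We work on the cone over $\mathbf P$, where $s$ is a function.

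*A product decomposition.* For $t\in\Sigma$, let $\mathfrak Y_t$ parametrize the following data:

* a scalar $s$;
* divisors $D_{ij,t}$ on $\Gamma_i$, of the same degrees as the parts of the $D_{ij}(\omega)$ above $t$;
* a section $\bar z$ of $\mathcal B$ on the direct image $E_t\subset\mathscr C$ of $\sum_{i,j}D_{ij,t}$, such that $\alpha\bar z-\beta s$ vanishes on $\sum_jD_{ij,t}$ for each $i$.

The point $\omega$ defines a base point of $\mathfrak Y_t$. Let $\mathfrak Y_t^\circ$ be the open set where $s\ne0$ and $E_t$ is reduced.

Étale locally at $\omega$, each divisor splits into its parts near the various points $t$. Above $t\notin\Sigma$ all zeros of $\alpha z-\beta s$ are simple, so these parts are determined by $(z,s)$. Goodness implies that $V\to\bigoplus_{t\in\Sigma}H^0(E_t,\mathcal B)$ is surjective. Hence, near $\omega$, our space is smooth over the fibre product of the $\mathfrak Y_t$ over the $s$-line.

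Moreover, $M_B$ is the inverse image of the product of the $\mathfrak Y_t^\circ$. Indeed, near $t\notin\Sigma$ either there is at most one zero, or $t\notin R$ and there is one zero on each sheet. In the second case, zeros on different sheets cannot have the same image in $\mathscr C$ when $s\neq0$.

The same description holds at $\omega_S$, with $\mathfrak Y_{t_a}$ replaced, for $a\in S$, by the model $\mathfrak Y'_{t_a}$ having one more marked point.

If $s(\omega)=0$, let $\mathfrak F_t$ be the geometric Milnor fibre of $s$ on $\mathfrak Y_t$ at the base point. If $s(\omega)\neq0$, normalize $s=1$ and let $\mathfrak F_t$ be the strict henselization of that fibre. Define $\mathfrak F_t^\circ$, $\mathfrak F'_t$ and $\mathfrak F_t'^{\circ}$ accordingly.

We apply smooth base change and the Künneth formulas for direct images [SGA4½, Th. finitude] and for nearby cycles [Ill94, 4.7]. They show that the stalk at $\omega$ is $\bigotimes_{t\in\Sigma}R\Gamma(\mathfrak F_t^\circ)$ if $s(\omega)\ne0$, and the derived inertia invariants of this product if $s(\omega)=0$. The same holds at each $\omega_S$. It therefore suffices to show, for $t=t_a$ with $a\in A$, that the fibre of
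$$R\Gamma(\mathfrak F_t^\circ)\longrightarrow R\Gamma(\mathfrak F_t'^{\circ})$$
lies in degrees $\ge2$. This map comes from a finite étale surjection, so it is injective on cohomology. It remains to show that it is bijective on connected components.

*Connected components.* Suppose $s\ne0$ and $E_t$ avoids $R$. Divisors on different sheets then have disjoint images in $\mathscr C$, and they determine $\bar z$. So $\mathfrak Y_t$ is there an open subset of $\mathbf G_m\times\prod\operatorname{Sym}\Gamma_i$, and likewise for $\mathfrak Y_t'$. Thus $\mathfrak F_t$ and $\mathfrak F_t'$ are normal, and passing to their dense open subsets does not change the components. If $s(\omega)\ne0$, both are local, and we are done.

Suppose $s(\omega)=0$. Let $\mathfrak Y_t^{\rm un}$ be the model with a single divisor on each $\Gamma_i$. Étale locally, $V\oplus\bar k$ maps smoothly to it. Hence it is smooth over the $s$-line at the base point, and its Milnor fibre $\mathfrak F_t^{\rm un}$ is connected. The map $\mathfrak F_t\to\mathfrak F_t^{\rm un}$ is finite and flat, so every component of $\mathfrak F_t$ surjects onto $\mathfrak F_t^{\rm un}$.

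Let $[z:0]$ be the image of $\omega$, and let $n=\operatorname{ord}_tz\le d/2$. Choose $\Xi\in V$ agreeing with $\xi$ to order $n$ at $\bar P_a$. The line $s\mapsto(z+s\,\Xi,s)$ gives a point of $\mathfrak F_t^{\rm un}$ at which the divisor on the sheet of $\bar P_a$ is $n\bar P_a$.

Every component of $\mathfrak F_t$ contains a point above this one. At such a point the new marked point has only one possible position. Since $\mathfrak F_t'\to\mathfrak F_t$ is finite and flat, the inverse image of each component is connected. ∎

### 3.4. The vanishing theorem

Let $\pi_S:M_S\to M$ be the projection, and put
$$\mathcal P=\operatorname{coker}\Big(\bigoplus_a\pi_{[\kappa]\setminus a,*}\bar{\mathbf Q}_\ell\to\pi_{[\kappa],*}\bar{\mathbf Q}_\ell\Big).$$

**Theorem 3.5.** *We have $H^i(M,\mathcal E\otimes\mathcal P)=0$ for $i<\kappa/3$.*

*Proof.* For $\varphi\in\{0,1,2\}^\kappa$, put $S=\varphi^{-1}\{1,2\}$ and
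$$\mathcal H(\varphi)=R\Gamma\big(\bar M_S\cap\{Q_a=P_a\text{ whenever }\varphi(a)=2\},\ Rj_*\mathcal E\big).$$
Pullback gives arrows $0\to1$ and restriction gives arrows $1\to2$. Together they form a commutative diagram.

The cube $S\mapsto\pi_{S*}\bar{\mathbf Q}_\ell$ comes from representations of the finite group $J\wr\mathfrak S_m$. By semisimplicity, $\mathcal P[-\kappa]$ is a direct summand of its total fibre. So it suffices to show that the total fibre of $\mathcal H$ on $(0\to1)^\kappa$ lies in degrees $\ge4\kappa/3$.

In each coordinate there is a triangle
$$\operatorname{fib}(1\to2)[-1]\to\operatorname{fib}(0\to1)\to\operatorname{fib}(0\to2).$$
Our complex is therefore an iterated extension of complexes $\mathcal C_{A,B}[-|B|]$, one for each partition $[\kappa]=A\sqcup B$. Here $\mathcal C_{A,B}$ is the total fibre on $(0\to2)^A\times(1\to2)^B$. We show that $\mathcal C_{A,B}$ lies in degrees $\ge|B|$ and also in degrees $\ge2|A|$. This is enough, because $\max(2|B|,\,2\kappa-|B|)\ge4\kappa/3$.

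*First bound.* Fix a vertex in the $A$-directions, and let $S\subset A$ be the set of coordinates equal to $2$. The map $M_{B\cup S}\to\tilde\Gamma^{B\cup S}$ is smooth. Indeed, the marked points lie above distinct points of $\mathscr C$, where they impose independent affine conditions on $z$.

By (P4) and (P2), the direct image of $\mathcal E$, restricted to $\{Q_a=P_a,\ a\in S\}=\tilde\Gamma^B$, lies in ${}^pD^{\ge|B|}$. By proper base change for $\bar M_{B\cup S}$, the total fibre in the $B$-directions is the compactly supported cohomology of this complex on $\prod_{b\in B}(\tilde\Gamma\setminus P_b)$. This product is affine, so (P3) gives the bound.

*Second bound.* Fix a vertex in the $B$-directions. It defines a closed subset $W\subset\bar M_B$. Put $U'=U-\sum_{b\in B}\bar Q_b$, and for $S\subset A$ put
$$W_S=W\cap\Big\{U'\ge\sum_{a\in S}\bar P_a\Big\}.$$
Embed $W_S$ in $\bar M_{B\cup S}$ by $Q_a=P_a$. Restrict $Rj_*\mathcal E$ to it, and regard the result as a complex on $W$. Let $\mathcal G$ be the total fibre of this cube. By (P1) and (P2), $\mathcal G\in{}^pD^{\ge N_0-\kappa}$. We must show that $H^i(W,\mathcal G)=0$ for $i<2|A|$.

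Consider the proper map $W\to\operatorname{Sym}\Gamma_1$ given by $U'$. Each fibre is finite over the linear subspace of $\mathbf P$ on which $\alpha z-\beta s$ vanishes along $U'$. We have $\deg U'\ge\deg\operatorname{div}\alpha+d$. So on the hyperplane $s=0$, this condition forces $z$ to vanish on a fixed divisor of degree at least $d/e$. The fibres thus have dimension at most $N_0-d/(2e)$.

The open set $W\setminus W_A$ is covered by the inverse images of the $|A|$ affine varieties $\operatorname{Sym}(\Gamma_1\setminus\bar P_a)$. By (P2), (P3) and Mayer–Vietoris,
$$H^i_c(W\setminus W_A,\mathcal G)=0\quad\text{for }i<d/(2e)-2\kappa,$$
and in particular for $i<2\kappa$.

Next, $\mathcal G|_{W_A}\in{}^pD^{\ge N_0-2\kappa}$. Let $W^{\rm bad}$ be the closure of the part of $W_A$ above the points that are not good. By Lemma 3.3 it has dimension at most $N_0-4\kappa$. By (P1) and (P2),
$$H^i_{W^{\rm bad}}(W_A,\mathcal G)=0\quad\text{for }i<2\kappa.$$
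Finally, on $W_A\setminus W^{\rm bad}$ the stalks of $\mathcal G$ lie in degrees $\ge2|A|$, by Lemma 3.4. The two localization sequences give the bound. ∎

### 3.5. Proof of Proposition 3.2

A family $\chi=(\chi_{ij})$ of characters of $J$ defines, through the Lang isogeny, a rank one sheaf $\mathcal E_\chi$ on each $\bar M_{\mathbf d}$. Its trace function is $\prod\chi_{ij}(D_{ij})$. Let $\Theta(\mathbf d,\chi)$ be the sum of this function over $M_{\mathbf d}(k)$.

By Fourier inversion on $J$, it is enough to prove two estimates, each with error $\ll c^Hq^{N_0-\kappa/6}$. By symmetry we may assume $d_{10}\ge d_{11}$.

1. If $\chi_{10}=\chi_{11}$, then $\Theta$ is unchanged when $(d_{10},d_{11})$ is replaced by $(d_{10}+1,d_{11}-1)$.
2. If $\chi_{10}\ne\chi_{11}$, then $\Theta$ is zero.

*Betti numbers.* The total dimension of $H_c^*(M_{\mathbf d},\mathcal E_\chi)$ is $\ll c^H$. To see this, apply the proof of Lemma 2.1 to the identities $f_i(z)=\prod_ju_{ij}$. The $u_{ij}$ with $j\ge1$ are normalized by their first nonzero coordinate, which gives $H^{O(1)}$ strata.

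The condition $z\in V^\circ$ says that the first jet of $f(z)$ vanishes nowhere. Equivalently, two fixed sections without common zero of a bundle of degree $2\deg f(z)+4g$ are contractions of this jet with auxiliary sections. These auxiliary sections form an affine space of constant dimension, so adjoining them does not change the total Betti number.

We now apply Theorem 3.5 to the space $M$ in which the two degrees are $m=d_{10}+\kappa$ and $d_{11}-\kappa$.

*Case 1.* Write $[a,b]$ for the irreducible representation of $\mathfrak S_{a+b}$ with two rows of lengths $a\geq b$. Let $M^+$ be the space obtained by merging $D_{10}$ and $D_{11}$. The sheaf $\mathcal E_\chi$ descends to $M^+$. By Young's rule, the difference of the two sums is the trace of Frobenius on
$$H^*_c\big(M^+,\mathcal E_\chi\otimes[d_{10},d_{11}]\big).$$
This group is a direct summand of $H^*_c(M_{\mathbf d},\mathcal E_\chi)$.

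The representation $[d_{10},\kappa]$ occurs in $\pi_{[\kappa]*}\bar{\mathbf Q}_\ell$, but not in the terms with fewer marked points. It is therefore a summand of $\mathcal P$. By Pieri's rule and the inequality $d_{11}\le d_{10}$, its direct image to $M^+$ contains $[d_{10},d_{11}]$.

Theorem 3.5 for $\chi^{-1}$ and Poincaré duality show that the displayed group vanishes in degrees $>2N_0-\kappa/3$. Deligne's bound on weights [Del80] gives the estimate.

*Case 2.* Put $\psi=\chi_{11}/\chi_{10}$. Let $M'\to M$ parametrize $\kappa$ ordered distinct points of $U$. The direct image of the sheaf $\prod_a\psi(\bar Q_a)$ is a summand of $\pi_{[\kappa]*}\bar{\mathbf Q}_\ell$. On it, $J^m$ acts by characters with exactly $\kappa$ nontrivial coordinates. Such characters do not occur in the terms with fewer marked points, so this sheaf is a summand of $\mathcal P$.

Moving the marked points into $D_{11}$ defines a finite étale surjection $M'\to M_{\mathbf d}$. It pulls $\mathcal E_\chi$ back to $\mathcal E_\chi\otimes\prod_a\psi(\bar Q_a)$. Hence $H^i(M_{\mathbf d},\mathcal E_\chi)=0$ for $i<\kappa/3$. The same holds for $\chi^{-1}$, and we conclude as in Case 1. ∎

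## 4. Proof of the main result

**Proposition 4.1.** *For each $\eta\in(0,1/N]$ there are $\eta'\in(0,\eta)$, $\delta>0$ and $q_0$ with the following property. Let $q\ge q_0$ and $p>\max\deg F_i$. Let $\theta$ be a type of sufficiently large size $H$, each of whose degrees is either large (at least $\eta H$) or small (at most $\eta'H$).*

1. *If no degree is small, then $m(\theta)=m_\infty+O(q^{-\delta H})$.*
2. *Otherwise there is a type $\theta'$ of size at most $H/2$, with $\mu(\theta')=\mu(\theta)$ and $m(\theta)=m(\theta')+O(q^{-\delta H})$.*

This implies Theorem 1.3. Start from $\eta_0=1/N$ and put $\eta_{n+1}=\eta_n'$. A type has $N+r+\tau$ degrees, so one of the first $N+r+\tau+1$ intervals $(\eta_{n+1}H,\eta_nH)$ contains none of them. Only finitely many values of $\eta$ are therefore needed.

Apply (2) repeatedly, until (1) applies or the size is bounded. In the second case $\mu(\theta)$ is bounded, and the required estimate for the last type is trivial. The successive sizes decrease geometrically and are at least $\mu(\theta)$, so the errors add up to $O(q^{-\delta\mu(\theta)})$.

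We now prove the proposition. A quantity is *negligible* if it is $O(c^Hq^{-\delta'H})$, where $c$ and $\delta'>0$ depend only on $\eta$ and the numerical data. For large $q$, a negligible quantity is $O(q^{-\delta'H/2})$. Note that $W_\theta(x)\le c^H$.

### 4.1. Choice of parameters

Fix generators $a^1,a^2,\dots$ of the monoid $L^+$, and write $y=(y_l)=\sum_\iota n_\iota a^\iota$ with $n_\iota\in\mathbf N$. Let $c_0$ be twice the sum of the weights of $G$ with respect to the $a^\iota$. Put
$$d=\lfloor\varepsilon H\rfloor,\qquad H_1=(c_0+3)\,d,\qquad H_2=24\,\tau\deg(G)\,H_1 .$$
Choose $\varepsilon>0$ so small that $H_2\sum_{\iota,l}a_l^\iota\le\eta H/2$. The constant $\eta'$ is chosen last, small in terms of $\varepsilon$.

Let $I$ be the set of $l$ for which $y_l$ is small. We call the other variables *large*. Define two elements of $L^+$:
$$a=\sum_\iota\max\big(0,\lfloor n_\iota/d\rfloor-1\big)\,a^\iota,\qquad y'=\sum_\iota\min(n_\iota,H_2)\,a^\iota .$$
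If $l\in I$, every $\iota$ with $a_l^\iota>0$ has $n_\iota<d$. If $l\notin I$, some such $\iota$ has $n_\iota>H_2$. This gives the following.

* For $l\in I$, we have $a_l=0$ and $y_l'=y_l$.
* For $l\notin I$, we have $1\le a_l\le2/\varepsilon$, $\ y_l-da_l\ge d$ and $y'_l\ge H_2$.
* The weight of $G$ with respect to $y-da$ is at most $c_0d$, and $\sum y_l'\le H/2$.

In particular $I\in\mathcal I$. If $F_i$ involves no large variable, all the $d_{ij}$ are small. Otherwise one of them is large, and we renumber so that it is $d_{i0}$.

### 4.2. The exceptional set

Fix the small variables $x_I$. Call $x_I$ *excluded* if $\Delta(x_I,\cdot)=0$, or if some $F_i(x_{I'},\cdot)$ with $I'\in\mathcal I$ and $I'\subset I$ is reducible over $\tilde K$. In that case every $x$ extending $x_I$ lies in $\Omega$.

Suppose that $x_I$ is not excluded. Then $G(x_I,\cdot)$ is squarefree over $\bar K$, because $p>\deg F_i$. We claim that $\Omega$ contains a negligible proportion of the $x$ extending $x_I$.

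For the condition $\Delta(x)=0$ this is the Schwartz–Zippel bound. Next let $I'\in\mathcal I$ with $I'\not\subset I$, and let $F_i$ involve a variable outside $I'$. The polynomial $F_i(x_{I\cap I'},\cdot)$ is irreducible. Substitute $u_l+u_l'Z$ for the variables outside $I'$. The result is irreducible in $(x_{I'\setminus I},u,u',Z)$ and separable in $Z$. Let $u,u'$ range over the sections of a bundle of degree $H$, and apply Lemma 2.3. It shows that $F_i(x_{I'},\cdot)$ is irreducible outside a negligible proportion.

This argument only uses that the large variables have degree at least $H_2$. From now on we fix a non-excluded $x_I$ and study the mean of $W_\theta$ over the large variables. All estimates are uniform in $x_I$.

### 4.3. Moving degree between the factors

**Lemma 4.2.** *Suppose that $F_1$ involves a large variable. Let $\theta_1,\theta_2$ have the same $\mathbf T$-torsor as $\theta$. Assume that they differ only in $\mathcal M_{10}$ and $\mathcal M_{11}$, and that these four classes have degree at least $H_1$. Then the means of $W_{\theta_1}$ and $W_{\theta_2}$ differ negligibly.*

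*Proof.* We first reduce to one variable. For $l\notin I$ put
$$x_l(Z)=\sum_{n=0}^{a_l}w_{ln}Z^n,\qquad w_{ln}\in H^0(\mathcal L_l\otimes\mathcal A^{-nd}).$$
If $w$ and $z\in H^0(\mathcal A^d)$ are uniformly distributed, so is $x=x(z)$. Moreover $x$ is independent of the vector $w^*=(w_{l,a_l})$, which we complete by $w_I^*=x_I$.

The polynomial $\phi(Z)=G(x(Z))$ has degree $e$ bounded in terms of $\varepsilon$. Since $G$ is homogeneous for the weights $a$, its leading coefficient is $G(w^*)$.

For each value of $Z$, the pair $(x(Z),x'(Z))$ is a surjective linear function of $w$. As $G(x_I,\cdot)$ is squarefree, the locus $\phi=\phi'=0$ has codimension two in $(w,Z)$-space. So $\phi$ is separable for generic $w$. Also, $F_1(x(Z))$ is irreducible in $\tilde K[w,Z]$, since it differs from $F_1(x_I,\cdot)$ by a triangular change of variables.

By Schwartz–Zippel and Lemma 2.3, after discarding a negligible proportion of $w$ we may assume that $\phi$ is separable of degree $e$ and that $F_1(x(Z))$ is irreducible over $\tilde K$.

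Put $\nu=\lfloor d/(2000e)\rfloor$. The coefficients of $G(x_I,\cdot)$ have degree at most $\deg(G)\,\eta'H$. So for $\eta'$ small, Lemma 2.2(2) shows that the pairs $(w,z)$ with
$$\operatorname{sing}\big(G(x)G(w^*)\big)>\nu\tag{4.1}$$
form a negligible proportion. In particular we may fix $w$ with $\operatorname{sing}G(w^*)\le\nu$.

We now partition the values of $z$. Fix a place $v_0$ once and for all. For $z$ with $\phi(z)\ne0$, let $S$ consist of $v_0$, the common zeros of the coefficients of $\phi$, and the multiple zeros of $\phi(z)$. Put
$$B=\sum_{v\in S}\big(1+v(\phi(z))\big)\,v.$$
Every $v\in S\setminus\{v_0\}$ is a multiple zero of $G(x)G(w^*)$. Hence $\deg B\le2\nu+2\deg v_0$ unless (4.1) holds, and we discard the larger $B$.

Group the remaining $z$ according to $B$ and the class of $z$ modulo $B$. Write the members of a group as $z_0+s_Bz'$, where $s_B$ is the canonical section of $\mathscr O(B)$ and $z'$ is a section of $\mathcal B=\mathcal A^d(-B)$.

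Substitute $z_0+s_BZ$ in each of the polynomials $F_i(x(Z))$ and $x_l(Z)$. Divide each by the $S$-part of its value at $z_0$, and drop those that become constant. The resulting polynomials $f_i$ reduce to nonzero constants at the places of $S$, and are primitive elsewhere. Their product has leading coefficient $\lambda$ with
$$\operatorname{sing}\lambda\le\nu+(e+1)\deg B\le\tfrac14\deg\mathcal B,\qquad\deg\lambda\le(c_0+1)\,d .$$
So Hypotheses 3.1 hold, and the group is exactly $V^\circ(k)$.

On this group the valuations of the $x_l$ and $F_i(x)$ at $S$ are constant, and admissibility outside $S$ is automatic. Thus the sum of $W_{\theta_1}$ over the group is $\sum_EA(\mathcal M(-E))$, where $\mathcal M$ is the family of classes of $\theta_1$. Here $E=(E_{ij})$ runs over the at most $c^H$ admissible decompositions of the $S$-parts that are compatible with the dropped factors, and each factor $x_l$ carries a single divisor. The same formula, with the same $E$, holds for $\theta_2$.

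By the choice of $H_1$, Proposition 3.2 applies term by term. There are $\ll q^{2\nu}$ divisors $B$, and $\deg\mathcal B\ge d/2$. So the two means differ by $\ll c^Hq^{2\nu-d/(800e)}$, which is negligible. ∎

Applying the lemma to each large $d_{ij}$ with $j\ge1$, we may assume that all of these equal $H_1$.

### 4.4. The sieve

Fix $D_{ij}\in|\mathcal M_{ij}|$ for $j\ge1$, and let $D$ be their sum. There are $\ll q^{\tau H_1}$ choices. The divisors $D_{i0}$ are then determined by $x$, and they lie in the required classes.

Let $\mathbf 1_v(x)$ be the indicator that the $D_{i0}$ are effective at $v$ and the family is admissible at $v$. It depends only on $x$ modulo $v^{1+v(D)}$. For $v\nmid D$, it equals $1$ unless two of the $x_l,F_i(x)$ vanish at $v$. Expand
$$\prod_v\mathbf 1_v=\prod_{v\mid D}\mathbf 1_v\ \sum_{E}\ \prod_{v\mid E}(\mathbf 1_v-1),$$
where $E$ runs over the reduced effective divisors prime to $D$. We keep only the terms with $\deg E\le H_2/2$.

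If $G(x)\ne0$, the error is at most $c^H$, and it is zero unless $\operatorname{sing}G(x)>H_2$. By Lemma 2.2(2) its mean is $\ll c^Hq^{-H_2/(12\deg G)}$. The $x$ with $G(x)=0$ contribute $\ll q^{-H_2/2}$ to the mean of the truncated sum. Both bounds remain negligible after summing over the $D_{ij}$.

Each retained term depends on $x$ modulo a divisor of degree at most $2\tau H_1+H_2/2\le H_2-2g$. The large variables are exactly equidistributed modulo such a divisor. Up to a negligible error, the mean of $W_\theta$ is therefore
$$\sum_{(D_{ij})_{j\geq1}}\ \sum_{\deg E\le H_2/2}\ \prod_{v\mid D}\int\mathbf 1_v\ \prod_{v\mid E}\int(\mathbf 1_v-1),\tag{4.2}$$
where the integrals are over the $v$-adic values of the large variables.

Define $\theta'$ by twisting the $\mathbf T$-torsor by $\mathcal A^{y'-y}$, keeping the $\mathcal M_{ij}$ with $j\ge1$, and adjusting the $\mathcal M_{i0}$. The small variables and their excluded values are unchanged. Local trivializations of $\mathcal A$ identify the functions $\mathbf 1_v$ for the two types. So (4.2) also computes the mean of $W_{\theta'}$, up to a negligible error.

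The small degrees of $\theta$ are unchanged in $\theta'$, and all other degrees of $\theta'$ are at least $H_1$. Averaging over $x_I$ proves Proposition 4.1(2).

### 4.5. The main term

Suppose that no degree is small. Then $I=\varnothing$, and after §4.3 we have $d_{ij}=H_1$ for all $j\ge1$. For $v\nmid D$ we have $\int(1-\mathbf 1_v)\ll q_v^{-2}$. So the restriction on $E$ in (4.2) can be removed at a negligible cost $\ll q^{\tau H_1-H_2/4}$. Put
$$\Phi_v(u)=\int_{\mathscr O_v^N}\ \sum_{(b_{ij})}\ \prod_{i,\,j\ge1}u_{ij}^{b_{ij}}\,dx .$$
The sum is over the admissible families of nonnegative integers with $\sum_jb_{ij}=v(F_i(x))$. Integrating the residue form over the $T_{ij}$ gives
$$\sigma_v=(1-q_v^{-1})^\tau\,\Phi_v(1).$$

By Lang–Weil, each irreducible factor of $G$ has valuation one, with the other factors units, on a set of measure $q_v^{-1}+O(q_v^{-3/2})$. For $n\ge2$, the local argument in Lemma 2.2 shows that $\{v(G)\ge n\}$ has measure $\ll\min(q_v^{-2},q_v^{-n/\deg G})$. Hence, for some $\delta_0>0$,
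$$\Phi_v(u)=1+q_v^{-1}\sum_{i,\,j\ge1}u_{ij}+O(q_v^{-1-\delta_0})\qquad\text{when }|u_{ij}|\le q_v^{\delta_0}.$$

For characters $\chi_{ij}$ of $J$, it follows that
$$\prod_v\Phi_v\big((\chi_{ij}(v)\,u_{ij}^{\deg v})\big)=\Psi_\chi(u)\prod_{i,\,j\ge1}L(\chi_{ij},u_{ij}/q).$$
Here $\Psi_\chi$ is holomorphic for $|u_{ij}|<q^{\delta_0/4}$, and $\Psi_1(1)=\prod_v\sigma_v$. The completed sum (4.2) is the average over $\chi$ of $\prod\bar\chi_{ij}(\mathcal M_{ij})$ times the coefficient of $\prod u_{ij}^{H_1}$ in this product.

The $L$-function of a nontrivial character is a polynomial. For the trivial character, $L(1,u/q)$ has a simple pole at $u=1$ and no other pole in $|u|<q$, and its coefficients tend to $hq^{1-g}/(q-1)$. By Cauchy's estimates,
$$m(\theta)=h^{-\tau}\Big(\frac{h\,q^{1-g}}{q-1}\Big)^\tau\prod_v\sigma_v+\text{negligible}=m_\infty+\text{negligible}.$$
This proves Proposition 4.1(1), and with it Theorems 1.3 and 1.2. ∎

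## 5. Applications

### 5.1. Hypersurfaces of large degree

Let $F(x_0,\dots,x_n)$ be absolutely irreducible of degree $e\ge2$. In the ring $\bar k[x,T]/(F-T_1\cdots T_e)$ the $T_j$ are prime, and inverting them gives a factorial ring. By Nagata's criterion the ring is factorial. It is thus the Cox ring of the projective hypersurface, which is a suspension with $\rho=1$.

By §1.2 we may take $\Omega=\{G=0\}$. The number of morphisms of degree $y$ on which no coordinate vanishes identically is therefore
$$\gamma(X)\,q^{(n+1)y}\big(1+O(q^{-\delta y})\big).$$
This is Theorem 0.2(1).

### 5.2. Casagrande–Druel varieties

Let $\mathcal Z$ be a smooth projective split toric variety with Cox ring $k[x]$. Let $\{F=0\}$ be a smooth geometrically irreducible divisor that is not torus invariant. A bundle $\mathbf P(\mathscr O\oplus\mathcal L)$ over $\mathcal Z$ has Cox ring $k[x,S_0,S']$. Let $X$ be its blow-up along $\{S'=F=0\}$.

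The centre is defined by a prime ideal generated by a regular sequence. Hence $\operatorname{Cox}(X)$ is the extended Rees algebra of that ideal:
$$\operatorname{Cox}(X)=k[x,S_0,S_1,T_0,T_1]/(F-T_0T_1),\qquad S'=T_0S_1 .$$
Theorem 1.2 applies, whatever the degree of $F$. For $\mathcal Z=\mathbf P^n$ the exceptional set is closed, which gives Theorem 0.2(2).

This construction gives the Fano manifolds of Casagrande and Druel [CD15] over projective space. It also gives the split members of the Fano threefold families 3-9 (a plane quartic) and 4-2 (a curve of bidegree $(2,2)$).

### 5.3. Intrinsic quadrics and trinomials

A relation $s_1t_1+\dots+s_nt_n$ with $n\ge3$, or $s_1t_1+\dots+s_nt_n+u^2$ with $n\ge2$, defines a suspension for every grading and every choice of smooth projective quotient having this Cox ring. The same holds for the relation $s_1t_1^2+s_2t_2+s_3t_3$ of the sextic del Pezzo surface of type $A_2$. For large $q$ and odd $p$, the conclusion of [Bou11] thus holds for all these varieties outside a thin set, without the positivity hypotheses made there.
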